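# Backward uniqueness for the Ricci flow at conical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a closed Ricci flow with asymptotically conical singularities is determined, among Type I flows, by the incomplete metric it leaves at the singular time. Isometries and parallel tensors of that metric propagate to all earlier times. The results need a connectedness hypothesis, which is automatic for Kähler singularity models. As an application, the Kähler–Ricci flow on compact Kähler surfaces is backward unique through all of its blow-down surgeries.

## 1. Results

We use backward time τ. A *flow* is a smooth solution of $\partial_\tau g=2\,\mathrm{Ric}$ on $M\times(0,T]$, with $M$ closed and connected. It is *Type I* if $|\mathrm{Rm}|\le C/\tau$.

The *regular set* Ω consists of the points near which the curvature stays bounded as τ→0, and $\Sigma=M\setminus\Omega$. On Ω the flow converges smoothly to the *terminal metric* $g(0)$.

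An *AC shrinker* is a complete, connected, noncompact, nonflat $(N,\bar g,f)$ that is asymptotic to a smooth cone along each end and satisfies
$$\mathrm{Ric}+\nabla^2f=\tfrac12\bar g,\qquad R+|\nabla f|^2=f.$$
We write $\bar g(\sigma), f(\sigma)$, σ>0, for its self-similar flow.

**Definition.** A flow has *conical singularities* if for each $p\in\Sigma$ there is an AC shrinker $N_p$ with the following property. Every sequence $\lambda_i\to0$ has a subsequence along which $(M,\lambda_i^{-1}g(\lambda_i\sigma),p)$ converges smoothly to the flow of $N_p$, with some base point.

Every AC shrinker models a singularity of a closed flow [St], and AC tangent flows are unique [LYZ]. We will use the condition

**(E)** the universal cover of each $N_p$ has one end.

It holds for all Kähler models by [MW], and for the non-Kähler shrinkers of [AK].

### Previous results

For complete flows with bounded curvature up to the final time, Kotschwar proved backward uniqueness [K1] and backward propagation of holonomy [K2] and of warped products [K4].

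At a singular time, the known results concern flows ending in an exact, unbounded cone. An AC shrinker is determined near infinity by its cone [KW], and it inherits Kähler [K5] and warped product [K4] structures from the cone. A flow terminating in a cone with quadratic curvature decay is a shrinker [K6].

For mean curvature flow, Daniels-Holgate and Hershkovits [DH] proved backward uniqueness when both flows have AC singularities. With Székelyhidi, they treated the conjugate linearized equation at nondegenerate cylindrical singularities [DHS].

I know of no earlier result that recovers a closed Ricci flow from a singular time-slice.

### New results

**Theorem A.** Let $(M,g)$ have conical singularities. Let $(\tilde M,\tilde g)$ be any Type I flow of the same dimension on $(0,T]$, and let $\psi:(\Omega,g(0))\to(\tilde\Omega,\tilde g(0))$ be a local isometry. Assume either

- (a) condition (E) holds, or
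- (b) Ω is dense and ψ extends to a smooth map $M\to\tilde M$.

Then ψ extends to a covering map $\Psi:M\to\tilde M$ with $\Psi^*\tilde g(\tau)=g(\tau)$ for all $\tau\in(0,T]$. If ψ is injective, Ψ is a diffeomorphism.

Nothing is assumed about the singularity models of $\tilde g$ or the topology of $\tilde M$. Case (b) with ψ the identity gives the equality $g=\tilde g$. Density is necessary for that equality, since otherwise one can pull back by a diffeomorphism supported in Σ.

**Theorem B.** Let $(M,g)$ have conical singularities and satisfy (E). Then every parallel tensor on $(\Omega,g(0))$ is the limit of a smooth family of $g(\tau)$-parallel tensors on $M$. In particular, if $g(0)$ is Kähler, its complex structure extends to $M$ and the flow is a Kähler–Ricci flow.

**Corollary C.** Under the hypotheses of Theorem B, $\mathrm{Isom}(M,g(\tau))=\mathrm{Isom}(\Omega,g(0))$. If Ω is connected and simply connected, then in Theorem A it suffices that ψ be given on one nonempty connected open set.

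**Corollary D.**

1. Theorems A and B apply to every volume-noncollapsed finite-time singularity of the Kähler–Ricci flow on a compact Kähler surface.
2. Consider two Kähler–Ricci flows on compact Kähler surfaces, starting at $t=0$ and continued through the blow-down surgeries of Song–Weinkove [SW]. Suppose they are isometric at one non-surgery time $t_0$. Then they have the same surgery times before $t_0$ and are isometric at all earlier times.

The forward direction is different: a flow can have many continuations out of a cone [AK]. We do not treat cylindrical singularities or Type II competitors.

### Method

We follow the idea of [K4]. The failure of a structure is measured by tensors satisfying a closed PDE–ODE system, and the singular space is treated as a terminal time-slice.

The plan of first proving decay and then applying a weight $\exp(\alpha\tau^{-\beta})$ comes from [DH]. The weight in §4 is of the type used in [ESS], [KW] and [DH].

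Ricci flow has an additional difficulty: the identification ψ is not defined on Σ. We construct it there by a monodromy argument for approximate isometries (§5). We then obtain one global Carleman estimate from a concave truncation of the soliton potential (§6).

We use freely Shi's estimates, Hamilton's compactness theorem, and Perelman's noncollapsing and pseudolocality theorems. Throughout, $\tau_j=2^{-j}$ and $j$ is large.

## 2. Geometric preliminaries

On an AC shrinker, $\partial_\sigma(4\sigma f)=4\sigma R>0$. Hence $\bar r^2=\lim_{\sigma\to0}4\sigma f(\sigma)$ exists everywhere. Outside a compact set, $\bar g(\sigma)$ extends smoothly to σ=0, and $\bar g(0)$ is a cone with radial function $\bar r$ [KW, Prop. 2.1]. For large $L$, the set $N(L)=\{\bar r\le L\}$ is a smooth compact domain and a deformation retract of $N$.

**Lemma 1.** A flow with conical singularities is Type I. The set Σ has a compact neighbourhood $W$ with finitely many components. There is a continuous function $r:W\to[0,r_0]$, with $r_0<1$, $r^{-1}(0)=\Sigma$ and $r^{-1}(r_0)=\partial W$, having the following properties.

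1. Off Σ, $r$ is smooth, and $|\nabla^k\mathrm{Rm}|\le C_kr^{-2-k}$ for τ≤T/2. For some $a\in(0,1)$, the function $w=r^{3/2}$ satisfies
$$|\nabla^kw|\le C_kwr^{-k},\qquad|\nabla w|\ge cw/r,\qquad\nabla^2w\ge cwr^{-2}g\tag{1}$$
on $\mathcal C=\{r>0,\ 0\le\tau\le ar^2\}$.
2. For each component of $W$ there are a model $N$ and embeddings $\iota_j$ of exhausting domains of $N$ such that
$$g_j(\sigma):=\tau_j^{-1}\iota_j^*g(\tau_j\sigma)\to\bar g(\sigma)$$
locally smoothly on $N\times(0,\infty)$. For each large $L$, the sets $\{r\le L\sqrt{\tau_j}\}$ in that component correspond under $\iota_j$ to domains converging smoothly to $N(L)$.

*Proof.* Fix $p\in\Sigma$ and $N=N_p$. Far out on $N$, large balls are almost Euclidean. By pseudolocality and Shi's estimates, there is $R_0$ such that convergence to $N$ is always smooth up to σ=0 on compact subsets of $\{\bar r>R_0\}$. Since $p$ is singular, every limit base point lies in $N(R_0)$. We can therefore choose $\iota_j$ for all large $j$ with $g_j\to\bar g$ and $\iota_j^{-1}(p)\in N(2R_0)$.

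Every subsequence of $\iota_j^{-1}\iota_{j+1}$ subconverges to a diffeomorphism Θ with $\Theta^*\bar g(\sigma)=\frac12\bar g(2\sigma)$. Since $N$ does not split off a line, its normalized potential is unique. Thus $\bar r\circ\Theta=\bar r/\sqrt2$.

It follows that the sets $B_j=\iota_j(N(8R_0))$ are nested and that $B_j\setminus B_{j+1}\subset\Omega$. Their intersection $\Sigma_p$ lies in Σ, because $R(\cdot,\tau_j)\ge c/\tau_j$ on $B_j$.

Suppose $\Sigma_{p'}$ meets $\Sigma_p$. Its $g(\tau_j)$-diameter is $O(\sqrt{\tau_j})$, so it lies in the $\iota_j$-image of a fixed compact set. Being singular, it lies in $B_j$. By symmetry $\Sigma_{p'}=\Sigma_p$. The sets $\Sigma_p$ are relatively open in the compact set Σ, so there are finitely many.

On the annuli $\iota_j\{4R_0<\bar r<16R_0\}$ consider the functions $\sqrt{\tau_j}\,\bar r\circ\iota_j^{-1}$. On overlaps their ratios tend to 1 in all scale-invariant norms. Glue them by a partition of unity with scale-invariant bounds, and set $r=0$ on Σ. Then $\tau_j^{-1/2}r\circ\iota_j\to\bar r$ locally smoothly on $\{\bar r>R_0\}$. Take $W=\{r\le r_0\}$ with $r_0$ small. This proves part 2.

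Convergence on the annuli gives the curvature bounds for $\tau\le cr^2$. Convergence on the sets $B_j$ then gives the Type I bound, which covers the remaining times.

On a cone, $\nabla^2r^{3/2}\ge\frac34r^{-1/2}g$. So (1) holds at τ=0 if $r_0$ is small. On $\mathcal C$, the metric and connection differ from those at τ=0 by $O(a)$ in scale-invariant norms. Hence (1) persists for small $a$. ∎

For any flow, call $\rho\le\sqrt T/2$ a *regular radius* at $x$ if $|\mathrm{Rm}|\le\rho^{-2}$ on $B_{g(\rho^2)}(x,\rho)\times(0,\rho^2]$.

**Lemma 2.** In a Type I flow, each $x\in\Omega$ has a regular radius $\rho\ge c(1+|R(x,0)|)^{-1/2}$. Consequently, for τ≤T/2,
$$|\nabla^k\mathrm{Rm}|(x,\tau)\le C_k(1+|R(x,0)|)^{1+k/2}.$$

*Proof.* Otherwise there are points $x_i$ and regular radii $\rho_i$, each more than half the supremum of the regular radii at $x_i$, with $\rho_i^2(1+|R(x_i,0)|)\to0$. Rescale by $\rho_i$.

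A subsequence converges to a complete solution on $(0,\infty)$ that is noncollapsed at all scales and has $R\ge0$ and $|\mathrm{Rm}|\le C/\tau$. Near the base point the convergence is smooth up to τ=0, and $R(x_\infty,0)=0$.

The strong maximum principle gives $R\equiv0$, so the limit is Ricci-flat and static. Letting τ→∞ shows that it is flat, hence Euclidean. By pseudolocality, $3\rho_i$ is then a regular radius for large $i$, a contradiction.

The derivative bounds follow from Shi's local estimates for $\tau\le\rho^2/2$, and from the Type I bound and Shi's estimates for larger τ. ∎

**Lemma 3.** Let $g(\tau)$, $0\le\tau\le2$, be a local solution with $|\mathrm{Rm}|\le K$ on a relatively compact ball $B_{g(\tau')}(x,1)$, where $\tau'\in[0,1]$. In $g(\tau')$-normal coordinates at $x$, all the metrics $g(\sigma)$, $\sigma\in[0,1]$, and their inverses extend holomorphically to a complex ball. Its radius and the bounds on the extensions depend only on $K$ and the dimension.

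*Proof.* The local Bando estimate [K3, Thm. 1.4] gives $|\nabla^m\mathrm{Rm}|\le CB^mm!$ on a ball of definite size for τ≤1, with $B$ and $C$ depending only on $K$ and the dimension.

Fix σ, and put $S=g(\sigma)$ and $u_m(\tau)=|\nabla_{g(\tau)}^mS|_{g(\tau)}/m!$. We have
$$\partial_\tau\nabla^mS=\sum_{l<m}\nabla^{m-1-l}(\partial_\tau\Gamma*\nabla^lS),$$
where the $l$-th product has $l+2$ terms. The Leibniz rule and $\sum_l\binom{m-1-l}{i-1}=\binom mi$ give
$$|u_m'|\le C(m+2)\sum_{i=0}^mB^iu_{m-i}.$$
Since $u_m(\sigma)=0$ for $m\ge1$, induction and ODE comparison give
$$u_m\le u_0(\sigma)(2B)^me^{2C(m+2)|\tau-\sigma|}.$$

In a radially parallel frame for $g(\tau')$, the components of $S$ at $\exp_x y$ are $\sum_m\nabla^mS(y,\dots,y)/m!$. This series converges for complex $y$ in a ball of definite size. The same holds for $\mathrm{Rm}(g(\tau'))$. The coordinate fields are obtained from the frame by solving the Jacobi equation along $s\mapsto sy$, so they are holomorphic too. Shrinking the ball bounds the inverses. ∎

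## 3. The PDE–ODE system and two integral inequalities

Let $D_\tau$ be the time derivative in evolving orthonormal frames, so that $D_\tau g=0$. Put $P=D_\tau+\Delta$. We treat two problems together.

**(M)** For a second solution $g'$, the *defect* is $g-g'$. Set
$$Y_k=\nabla^k(g-g')\quad(k=0,1,2),\qquad X=\nabla\mathrm{Rm}-\nabla'\mathrm{Rm}'.$$

**(P)** For a tensor $J$ with $D_\tau J=0$, the *defect* is $\nabla J$. Set
$$Y_0=0,\qquad Y_k=\nabla^kJ\quad(k=1,2),\qquad X=(\nabla\mathcal R)\cdot J.$$
Here $\mathcal R$ is the curvature, viewed as a two-form with values in skew endomorphisms, and these act on tensors as derivations.

Let ℓ be $r$, $\sqrt\tau$ or 1. We say the data are *bounded at scale* ℓ if $|\nabla^k\mathrm{Rm}|\le C_k\ell^{-2-k}$ and, in addition,

- in (M), $g'\ge cg$ and $|\nabla^kg'|\le C_k\ell^{-k}$;
- in (P), $|\nabla^kJ|\le C_k\ell^{-k}$.

The next lemma is a scale-invariant form of the systems in [K1, K2].

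**Lemma 4.** The tuple $Z=(X,Y_0,Y_1,Y_2)$ solves a homogeneous linear system $\partial_\tau Z=\mathcal LZ$ of second order. Its coefficients are polynomial in the metrics, their inverses and their derivatives. If the data are bounded at scale ℓ, then $Y=(\ell^{k-3}Y_k)_{k=0}^2$ and $X$ satisfy
$$|PX|\le C\ell^{-2}(|X|+|Y|),\qquad|D_\tau Y|\le C\ell^{-2}(|X|+|Y|)+C\ell^{-1}|\nabla X|.\tag{2}$$

*Proof.* In (M), $\Gamma'-\Gamma=g'^{-1}*Y_1$. Hence $\mathrm{Rm}-\mathrm{Rm}'$ and $\partial_\tau Y_0=2(\mathrm{Ric}-\mathrm{Ric}')$ are linear in $Y_1,Y_2$. Differentiating gives
$$\partial_\tau Y_1=2\operatorname{tr}X+g'^{-1}*\mathrm{Ric}'*Y_1+\nabla\mathrm{Ric}*Y_0,\qquad\partial_\tau Y_2=\nabla\partial_\tau Y_1+\nabla\mathrm{Ric}*Y_1.$$
Subtracting the evolution equations for $\nabla\mathrm{Rm}$ and $\nabla'\mathrm{Rm}'$ gives
$$(\partial_\tau+\Delta)X=(\Delta'-\Delta)\nabla'\mathrm{Rm}'+g^{-1}*\mathrm{Rm}*\nabla\mathrm{Rm}-g'^{-1}*\mathrm{Rm}'*\nabla'\mathrm{Rm}'.$$
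The right side is linear in $X,Y_0,Y_1,Y_2$.

In (P), the commutator $[D_\tau,\nabla_i]$ is $-R_{ip}\nabla_p$ plus a multiple of the action of $\nabla_p\mathcal R_{pi}$. So $D_\tau Y_1$ is a trace of $X$ plus $\mathrm{Ric}*Y_1$. Likewise $D_\tau Y_2$ is a trace of $\nabla X$ plus $\nabla\mathrm{Rm}*Y_1+\mathrm{Rm}*Y_2$.

Hamilton's equation expresses $P\mathcal R_{ij}$ as a combination of $R_{ijpq}\mathcal R_{pq}$ and $[\mathcal R_{ip},\mathcal R_{jp}]$. Thus each term of $P\nabla\mathcal R$ is either a bracket $[\mathcal R,\nabla\mathcal R]$, or a contraction that leaves the endomorphism part of $\mathcal R$ or $\nabla\mathcal R$ untouched. Since $\mathcal R\cdot J$ is the antisymmetrization of $Y_2$, we get
$$PX=\mathrm{Rm}*X+\nabla^2\mathrm{Rm}*Y_1+\nabla\mathrm{Rm}*Y_2.$$

In both cases (2) follows by counting derivatives and using $|\partial_\tau\ell|\le\ell^{-1}$. ∎

The first inequality in (2) contains no $\nabla X$ term. This is essential in §6.

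Below, integrals are taken against $dV_{g(\tau)}\,d\tau$. A *test tensor* has compact spatial support and vanishes at both ends of the time interval.

**Lemma 5.** Let $X$ be a test tensor, φ a smooth function and κ a constant. Put
$$v=e^\varphi X,\qquad Q=|\nabla\varphi|^2-\varphi_\tau,\qquad\mathcal E=|\nabla\mathrm{Rm}|+|\mathrm{Rm}||\nabla\varphi|+|\nabla\Delta\varphi|.$$
Then
$$\begin{aligned}\iint e^{2\varphi}\Big|PX+\Big(\frac R2-\frac\kappa{2\tau}\Big)X\Big|^2\ \ge\ &\iint\Big(4\nabla^2\varphi-2\mathrm{Ric}+\frac\kappa\tau g\Big)(\nabla v,\nabla v)\\&+\iint\Big(2\langle\nabla\varphi,\nabla Q\rangle-Q_\tau-\frac\kappa\tau Q\Big)|v|^2-C\iint\mathcal E|v||\nabla v|.\end{aligned}\tag{3}$$
If $|R|\le C\ell^{-2}$ and $-\varphi_\tau\ge\mu\ell^{-2}$ on the support of a test tensor $Y$, with μ a large constant, then
$$\mu^2\iint\ell^{-4}|Y|^2e^{2\varphi}\le C\iint|D_\tau Y|^2e^{2\varphi}.\tag{4}$$

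*Proof.* Put $S=\Delta+Q$ and $A=(D_\tau+R/2)-(2\nabla_{\nabla\varphi}+\Delta\varphi)$. The left side of (3) is
$$\iint\big|Sv+(A-\tfrac\kappa{2\tau})v\big|^2\ge2\iint\big\langle Sv,(A-\tfrac\kappa{2\tau})v\big\rangle.$$
Integrate by parts, using $\partial_\tau dV=R\,dV$. Up to errors bounded by $C\iint\mathcal E|v||\nabla v|$,
$$\begin{aligned}2\iint\langle\Delta v,(D_\tau+R/2)v\rangle&=-2\iint\mathrm{Ric}(\nabla v,\nabla v),\\-2\iint\langle\Delta v,(2\nabla_{\nabla\varphi}+\Delta\varphi)v\rangle&=4\iint\nabla^2\varphi(\nabla v,\nabla v),\\2\iint\langle Qv,Av\rangle&=\iint(2\langle\nabla\varphi,\nabla Q\rangle-Q_\tau)|v|^2,\\-\iint\tfrac\kappa\tau\langle Sv,v\rangle&=\iint\tfrac\kappa\tau(|\nabla v|^2-Q|v|^2).\end{aligned}$$
Their sum is (3). For (4), integrate $\partial_\tau(\ell^{-2}|Y|^2e^{2\varphi}dV)$ and apply Cauchy–Schwarz. ∎

## 4. Decay outside the core

For Theorem A, take $g'=\psi^*\tilde g$ on $\Omega\times[0,T]$. For Theorem B, extend the given parallel tensor to $\Omega\times[0,T]$ by $D_\tau J=0$. We call ψ, respectively $J$, the *given data*.

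In both cases $Z=0$ at τ=0. Lemma 2, applied to $\tilde g$, gives $|\nabla'^k\mathrm{Rm}'|\le C_kr^{-2-k}$. Integrating from τ=0 then shows that the data are bounded at scale $r$ on $\mathcal C$.

Call a sequence of tensors *negligible* if, for each $k$, its $C^k$ norms are at most $C_k\exp(-c_k\tau_j^{-1/4})$ for some $c_k>0$. Bounds of this form survive taking positive powers, multiplying by powers of $\tau_j$, and summing tails.

By interpolation, such a $C^0$ bound together with derivative bounds $\tau_j^{-C_k}$ gives negligibility on slightly smaller sets. In a Type I flow, the $C^k$ norms defined by the metrics $g(\tau)$, $\tau\ge\tau_j/2$, agree up to factors $\tau_j^{-C_k}$. So it does not matter which of these norms we use, or whether we rescale.

**Proposition 6.** For large $L$, the defect is negligible on $(M\setminus\{r<L\sqrt{\tau_j}\})\times[0,\tau_j]$.

*Proof. Step 1: compact subsets of Ω.* Work in $g(0)$-normal coordinates, which are also normal coordinates for $g'(0)$. By Lemma 3, $g$ and $g'$ are bounded and holomorphic on a fixed complex ball for small τ. So is $J$, which is obtained by radial parallel transport at τ=0 followed by a linear ODE in τ. Hence so are $Z$ and the coefficients of $\mathcal L$.

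Iterate $Z=\int_0^\tau\mathcal LZ$ a total of $k$ times, using Cauchy estimates on $k$ equally spaced balls. On the ball of half the radius,
$$|Z|\le C(Ck^2\tau)^k/k!\le C(C'k\tau)^k.$$
Take $k=\lfloor1/(eC'\tau)\rfloor$. On each compact subset of Ω we obtain
$$|\nabla^mZ|\le C_me^{-c_0/\tau}.\tag{5}$$
Fix $c_0$ for the set $M\setminus\{r<r_0/4\}$.

*Step 2: a Carleman estimate on the conical region.* For small $s>0$ put
$$r_s=\sqrt{s/a},\qquad\lambda=c_0/s,\qquad\theta=1-\tau/s,\qquad\varphi=\lambda\theta w,\qquad\Lambda=\lambda r_s^{3/2}=cs^{-1/4}.$$
On $D=\{\tau\ge0,\ \varphi\ge\Lambda\}$ we have $r\ge r_s$ and τ<s. Thus $D\subset\mathcal C$.

Here $Q=|\nabla\varphi|^2+\lambda w/s$, and so
$$2\langle\nabla\varphi,\nabla Q\rangle-Q_\tau=(4\nabla^2\varphi+2\mathrm{Ric})(\nabla\varphi,\nabla\varphi)+4\lambda^2\theta|\nabla w|^2/s.$$
Since φ≥Λ is large, (1) shows that this is at least $c\varphi^3r^{-4}$ on $D$. We also have
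$$4\nabla^2\varphi-2\mathrm{Ric}\ge c\varphi r^{-2}g,\qquad\mathcal E\le C\varphi r^{-3},\qquad-\varphi_\tau\ge\Lambda/s\ge\Lambda r^{-2}.$$

Apply (3) with κ=0 and (4) with ℓ=r, and use $e^{2\varphi}|\nabla X|^2\le2|\nabla v|^2+C\varphi^2r^{-2}|v|^2$. For test tensors supported in $D$ this gives
$$\Lambda\iint\big(r^{-2}|\nabla X|^2+r^{-4}(|X|^2+|Y|^2)\big)e^{2\varphi}\le C\iint(|PX|^2+|D_\tau Y|^2)e^{2\varphi}.\tag{6}$$

*Step 3: cutoffs.* Multiply our $X$ and $Y$ by two cutoffs. The first vanishes for φ≤Λ and equals 1 for φ≥2Λ. The second equals 1 for $r\le r_0/2$ and vanishes near $r=r_0$. Since $Z=0$ at τ=0, the results are test tensors.

For small $s$, the terms coming from (2) are absorbed by the left side of (6). The first cutoff contributes at most $s^{-C}e^{4\Lambda}$. The second contributes at most $s^{-C}$, by (5) and $\varphi\le c_0/s$.

On $\{\tau\le s/2,\ 4r_s\le r\le r_0/2\}$ we have φ≥4Λ. So the integral of $|X|^2+|Y|^2$ over this set is at most $s^{-C}e^{-4\Lambda}$. Each space or time derivative of $Z$ there is bounded by a power of $1/s$. Take $s=2\tau_j$ and interpolate. Together with (5), this proves the proposition for $L\ge5\sqrt{2/a}$. ∎

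## 5. Crossing the core

**Proposition 7.** Under (E), or in case (b) of Theorem A, the given data extend smoothly over Σ, and the defect of the extension is negligible on $M\times[\tau_{j+1},\tau_j]$.

*Proof.* Fix a component of $W$, with model $N$. We use the flows $g_j(\sigma)$ on $N$ and $\tilde g_j(\sigma)=\tau_j^{-1}\tilde g(\tau_j\sigma)$ on $\tilde M$, for $\sigma\in[\frac12,1]$. By the Type I bounds and noncollapsing, they have uniformly bounded geometry, and Lemma 3 applies uniformly to both. Embed $\tilde M$ in a Euclidean space, so that maps into $\tilde M$ can be subtracted. In (P), rescale tensors so as to preserve their norms.

An *approximate solution* on an open set $U\subset N$ is a sequence $F_j$ whose defect is negligible on compact subsets of $U$, uniformly in σ.

- In (M), the $F_j$ are maps to $\tilde M$, with defect $g_j(\sigma)-F_j^*\tilde g_j(\sigma)$.
- In (P), they are bounded tensors with $D_\sigma F_j=0$, with defect $\nabla F_j(\sigma)$.

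Two sequences are *equivalent* if their difference is negligible on compact subsets.

*Step 1: uniqueness.* Suppose two sequences have negligible defect at σ=1 on a connected set $U$ and are equivalent near one point. We claim they are equivalent on $U$.

In (P), integrate the derivative of their difference along paths, and then use the ODE in σ.

In (M), $\nabla dF_j$ is negligible, since it is given by the difference of the connections of $g_j(1)$ and $F_j^*\tilde g_j(1)$. So along a path γ, the 1-jet of $F_j$ solves
$$(F\circ\gamma)'=dF(\gamma'),\qquad\nabla_{\gamma'}dF=0$$
up to a negligible error. Gronwall's inequality gives the $C^0$ bound on the difference. The higher derivatives of $F_j$ are bounded, so interpolation proves the claim.

*Step 2: continuation.* We claim there is δ>0 such that every approximate solution near any $x\in N$ is equivalent, near $x$, to one on $B(x,\delta)$.

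In (M), let $I_j$ be the isometric factor in the polar decomposition of $dF_j(x)$. Set
$$G_j=\exp_{F_j(x)}\circ\, I_j\circ\exp_x^{-1},$$
using the metrics at σ=1. In (P), extend $F_j(x,1)$ by radial parallel transport and then by $D_\sigma G_j=0$. The argument of Step 1, applied along radial geodesics, shows that $G_j$ is equivalent to $F_j$ near $x$.

In (M), $G_j$ is the identity map in normal coordinates. In (P), it is obtained from linear ODEs with holomorphic coefficients. In both cases Lemma 3 shows that the defect of $G_j$ is bounded and holomorphic on a complex ball of a uniform radius 3δ. The defect is negligible on some real ball about the origin, of radius independent of $j$.

We now use the two-constants theorem. A bounded holomorphic function on $\{|z|<3\delta\}$ that is at most ε on a fixed real segment is at most $C\varepsilon^\vartheta$ on $\{|z|\le2\delta\}$, for some ϑ>0. Apply this on the complexification of each real line through the origin, and interpolate. The defect of $G_j$ is then negligible on $B(x,\delta)$.

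*Step 3: monodromy.* By Steps 1 and 2, the germs of approximate solutions, modulo equivalence, form a covering space of $N$. By Proposition 6, the given data define a section of it over $\{\bar r>L\}$.

Let $E$ be a component of $\{\bar r>L\}$ for which $\pi_1(E)\to\pi_1(N)$ is onto. The component of the covering that contains the section over $E$ then has one sheet. So that section extends over $N$.

Cover $N(9L)$ by finitely many open sets on which the section has representatives. Use the given data on $E$, and choose the other sets to avoid $E\cap\{\bar r\ge2L\}$. Average the representatives with a partition of unity; in (M), follow this by nearest-point projection to $\tilde M$. The representatives are equivalent on overlaps, so the result is an approximate solution near $N(9L)$.

Transfer it to $M$, and put $K_j=\{r\le8L\sqrt{\tau_j}\}$ in our component of $W$. We obtain $F_j$, defined near $K_j$, with two properties:

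- its defect is negligible for $\tau\in[\tau_{j+1},\tau_j]$;
- it equals the given data near the part of $K_j\setminus K_{j+2}$ that lies in the chosen end.

Both $F_j$ and $F_{j+1}$ have negligible defect at time $\tau_{j+1}$, and they agree near a boundary component of $K_{j+1}$. Step 1, applied through $\iota_{j+1}$, gives
$$F_{j+1}-F_j\ \text{ is negligible on }K_{j+1}.\tag{7}$$

*Step 4: the limit under (E).* The group $\pi_1(N)$ is finite [W]. So (E) says that $\{\bar r>L\}$ is connected and that its fundamental group surjects onto $\pi_1(N)$.

Perform Step 3 on every component of $W$, and extend $F_j$ to $M$ by the given data. In (P), also extend it to all $\tau\in(0,T]$ by $D_\tau F_j=0$. Transport by this ODE between $\tau_j$ and $T$ changes $C^k$ norms by at most a power of $\tau_j$.

By (7), $F_{j+1}-F_j$ is negligible on $M$. Hence $F_j$ converges smoothly to a limit $F$ that agrees with the given data on Ω. The difference $F-F_j$ is negligible. Therefore so is the defect of $F$ on $M\times[\tau_{j+1},\tau_j]$.

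*Step 5: case (b).* The component of $W$ retracts onto $K_j\cong N(8L)$. We may therefore lift everything to the finite universal covers of this component and of $N$.

Fix a component $\hat E$ of the lift of $W\setminus\Sigma$. For each $j$ it corresponds to an end of the cover of $N$. There are finitely many ends, and we treat the corresponding subsequences separately. The condition on $\pi_1$ is now vacuous, so Step 3 yields maps $F_j$ satisfying (7).

Each $x\in\hat E\cap K_j$ lies in $K_i\setminus K_{i+1}$ for some $i\ge j$. Near $x$,
$$\psi-F_j=\sum_{l=j}^{i-1}(F_{l+1}-F_l),$$
which is negligible uniformly in $x$. Repeating this for each $\hat E$ shows that the defect of ψ is negligible on $\Omega\times[\tau_{j+1},\tau_j]$. Since ψ is smooth on $M$ and Ω is dense, the same bounds hold on $M$. ∎

## 6. Proof of Theorems A and B

Let Ψ, respectively $J$, be the extension from Proposition 7. In (M), the defect is small, so Ψ is an immersion and $g'=\Psi^*\tilde g$ is a flow on $M$.

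For small τ the data are bounded at scale $\sqrt\tau$. Thus (2) holds on all of $M$ with $\ell=\sqrt\tau$, and
$$|\nabla^kZ|\le C_k\exp(-c_k\tau^{-1/4}).\tag{8}$$

**Lemma 8.** For small τ there is a smooth function $h(\cdot,\tau)$ on $M$ with
$$|D_\tau^l\nabla^kh|\le C_{k,l}\tau^{-l-k/2},\qquad\mathrm{Ric}+\nabla^2h\le\Big(\frac12+\frac1{64}\Big)\frac g\tau.$$

*Proof.* On each model choose $b>0$ so that $\mathrm{Ric}\le\bar g/2$ on $\{f\ge b\}$. Let χ be smooth and concave, with χ′=1 on $(-\infty,b]$ and χ=0 on $[2b,\infty)$. Then χ(f) has compact support, and
$$\mathrm{Ric}+\nabla^2\chi(f)=\tfrac12\chi'\bar g+(1-\chi')\mathrm{Ric}+\chi''df\otimes df\le\tfrac12\bar g.$$

For $\tau/\tau_j\in[\frac12,2]$, define $h_j(x,\tau)=\chi(f(\iota_j^{-1}x,\tau/\tau_j))$ in each component of $W$, and extend by zero.

Take $L$ so large that, outside $\{r\le L\sqrt{\tau_j}\}$, we have $h_j=0$ and $\mathrm{Ric}\le g/(2\tau)$. Inside that set, the required bounds hold for large $j$ by smooth convergence.

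Finally, glue the $h_j$ by a partition of unity in $\log\tau$. The Hessian inequality is preserved by convex combinations whose coefficients depend only on time. ∎

Apply Lemma 5 with
$$\varphi=\alpha\tau^{-1/8}-h/2,\qquad\kappa=17/16.$$
All constants below are independent of α. By Lemma 8,
$$4\nabla^2\varphi-2\mathrm{Ric}+\frac\kappa\tau g\ge\frac g{32\tau},\qquad|\nabla\varphi|\le C\tau^{-1/2},\qquad\mathcal E\le C\tau^{-3/2}.$$
Moreover $Q=\frac\alpha8\tau^{-9/8}+\frac14|\nabla h|^2+\frac12h_\tau$. Since $\frac98-\kappa=\frac1{16}$,
$$2\langle\nabla\varphi,\nabla Q\rangle-Q_\tau-\frac\kappa\tau Q\ge\Big(\frac\alpha{128}\tau^{-1/8}-C\Big)\tau^{-2}.$$
Also $-\varphi_\tau\ge c\alpha/\tau$ for large α. Add (3) to $\alpha^{-1}$ times (4). For test tensors on $M\times(0,2\tau_*]$, with $\tau_*$ small and α large, we get
$$\iint\Big(\frac{|\nabla X|^2}\tau+\frac\alpha{\tau^2}(|X|^2+|Y|^2)\Big)e^{2\varphi}\le C\iint\Big(|PX|^2+\frac1\alpha|D_\tau Y|^2\Big)e^{2\varphi}.\tag{9}$$

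Multiply our $X$ and $Y$ by a cutoff in time that equals 1 for $\tau\le\tau_*$ and vanishes near $2\tau_*$. Inequality (9) applies to the results. Indeed, the errors from a further cutoff at τ=ε tend to zero with ε, by (8) and $\frac18<\frac14$.

For large α the terms coming from (2) are absorbed. In particular, the only $\nabla X$ term on the right carries the factor $1/\alpha$. What remains is supported in $[\tau_*,2\tau_*]$. Since $h$ is bounded,
$$\int_0^{\tau_*/2}\!\!\int_M(|X|^2+|Y|^2)\le C\exp\Big(2\alpha\big(\tau_*^{-1/8}-(\tau_*/2)^{-1/8}\big)\Big).$$
Letting α→∞ gives $Z=0$ for $\tau\le\tau_*/2$.

On $[\tau_*/2,T]$, (2) holds with ℓ=1. Kotschwar's theorem ([K1]; see [K4, Thm. 7.1]) says that on a smooth closed flow, a solution of such a system that vanishes at the smallest τ vanishes identically. So $Z\equiv0$.

In (M), Ψ is thus a local isometry of closed manifolds at every time, hence a covering. It satisfies $\Psi^{-1}(\tilde\Omega)=\Omega$. So if ψ is injective, the covering has one sheet. This proves Theorem A.

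In (P), $J(\tau)$ is parallel. Suppose $J(0)$ is an orthogonal complex structure. Then so is $J(\tau)$ on Ω, because $D_\tau J=0$, and hence on $M$, because it is parallel. The Ricci endomorphism then commutes with $J$, so $\partial_\tau J=D_\tau J=0$. This proves Theorem B. ∎

## 7. Proof of the corollaries

**Corollary C.** By forward uniqueness and [K1], $\mathrm{Isom}(M,g(\tau))$ is independent of τ. It therefore restricts injectively to $\mathrm{Isom}(\Omega,g(0))$. Theorem A shows that the restriction is onto.

For the second claim, both terminal metrics are real-analytic by Lemma 3. Continue the local isometry along a compact path in Ω using exponential maps, as in [KN, Ch. VI, §6]. The terminal curvature at the image points equals that along the path, so it is bounded. By Lemma 2, a $\tilde g(0)$-ball of definite radius about each image point is relatively compact in $\tilde\Omega$. Hence the continuation never stops. Since Ω is simply connected, we obtain a local isometry $\Omega\to\tilde\Omega$, and Theorem A applies to it. ∎

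**Corollary D.** (1) Such a singularity contracts finitely many disjoint (−1)-curves, and the flow converges smoothly away from them [SW]. The flow is Type I [CHM, Thm. A]. Every blow-up limit based on a contracted curve is the Feldman–Ilmanen–Knopf shrinker on $\mathcal O_{\mathbb P^1}(-1)$ [CCD, Thm. B]. This shrinker is AC, simply connected and one-ended. So the flow has conical singularities and satisfies (E).

(2) As $t$ decreases to a surgery time, the continued flow converges smoothly to the terminal metric away from the finitely many blown-down points [SW].

Let $t_1<t_0$ be the last surgery time of either flow. By [K1], the two flows are identified on $(t_1,t_0]$. Their limits as $t\downarrow t_1$ therefore agree off a finite set.

By Lemmas 1 and 2, the blown-down points of either flow are exactly the points near which this common limit has unbounded curvature. So both flows have a surgery at $t_1$, and their terminal metrics are isometric. By part (1) and Theorem A, the flows are isometric just before $t_1$.

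There are finitely many surgeries, so repeating the argument and finally applying [K1] completes the proof. ∎

## References

- [AK] S. Angenent, D. Knopf, *Ricci solitons, conical singularities, and nonuniqueness*, arXiv:1909.08087.
- [CCD] C. Cifarelli, R. Conlon, A. Deruelle, *On finite time Type I singularities of the Kähler–Ricci flow on compact Kähler surfaces*, J. Eur. Math. Soc.
- [CHM] R. Conlon, M. Hallgren, Z. Ma, *Non-collapsed finite time singularities of the Ricci flow on compact Kähler surfaces are of Type I*, arXiv:2502.19804.
- [DH] J. M. Daniels-Holgate, O. Hershkovits, *Backwards uniqueness for mean curvature flow with asymptotically conical singularities*, arXiv:2507.16805.
- [DHS] J. M. Daniels-Holgate, O. Hershkovits, G. Székelyhidi, *Generic mean curvature flow has finitely many singularities*, arXiv:2610.12763.
- [ESS] L. Escauriaza, G. Seregin, V. Šverák, *Backward uniqueness for parabolic equations*, Arch. Ration. Mech. Anal. 169 (2003).
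- [K1] B. Kotschwar, *Backwards uniqueness for the Ricci flow*, Int. Math. Res. Not. (2010).
- [K2] B. Kotschwar, *Ricci flow and the holonomy group*, J. Reine Angew. Math. 690 (2014).
- [K3] B. Kotschwar, *A local version of Bando's theorem on the real-analyticity of solutions to the Ricci flow*, arXiv:1111.0355.
- [K4] B. Kotschwar, *Backward propagation of warped product structures and asymptotically conical shrinkers*, arXiv preprint, January 2024.
- [K5] B. Kotschwar, *Kählerity of shrinking gradient Ricci solitons asymptotic to Kähler cones*, arXiv:1701.08486.
- [K6] B. Kotschwar, *Ricci flows which terminate in cones*, arXiv:2401.00607.
- [KN] S. Kobayashi, K. Nomizu, *Foundations of Differential Geometry I*, Interscience, 1963.
- [KW] B. Kotschwar, L. Wang, *Rigidity of asymptotically conical shrinking gradient Ricci solitons*, J. Differential Geom. 100 (2015).
- [LYZ] Y. Li, L. Yan, W. Zhang, *On the geometry of asymptotically conical Ricci shrinkers (II): strong uniqueness*, arXiv:2610.41345.
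- [MW] O. Munteanu, J. Wang, *Topology of Kähler Ricci solitons*, J. Differential Geom. 100 (2015).
- [St] M. Stolarski, *Closed Ricci flows with singularities modeled on asymptotically conical shrinkers*, arXiv:2202.03386.
- [SW] J. Song, B. Weinkove, *Contracting exceptional divisors by the Kähler–Ricci flow*, I: Duke Math. J. 162 (2013); II: Proc. London Math. Soc. 108 (2014).
- [W] W. Wylie, *Complete shrinking Ricci solitons have finite fundamental group*, Proc. Amer. Math. Soc. 136 (2008).
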